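\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,enumerate,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem*{claim*}{Claim}

\newcommand{\R}{\mathbb{R}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\tp}{\operatorname{tp}}
\newcommand{\eps}{\varepsilon}
\newcommand{\set}[2]{\{#1 \mid #2\}}
\newcommand{\defn}[1]{{\bf #1}}

\begin{document}

\title{Nearly optimal cell decompositions and some consequences}
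\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in a weakly o-minimal theory, all the $\phi$-types in $d$ variables over $n$ parameters can be compressed using only $n^{d+o(1)}$ instances of a single formula. In particular, an arrangement of $n$ sets from a definable family in $\R^d$ can be decomposed into $n^{d+o(1)}$ cells of constant complexity. The exponent is optimal; the known exponents were $2d-4$ for semialgebraic families ($d\geq4$) and $2d-2$ for o-minimal ones. We deduce a cutting lemma with optimal exponent and extend the semialgebraic Zarankiewicz bound to o-minimal structures in all dimensions. The main tool is a separation theorem for NIP theories.
\end{abstract}

\maketitle

\section{Introduction}

Let $\phi(x;y)$ be a formula with $|x|=d$ in an o-minimal, or just weakly o-minimal, theory. Over a set $B$ of $n$ parameters there are $O(n^d)$ $\phi$-types \cite{ADHMS}. When $d=1$ more is true: the line splits into $O(n)$ convex sets, each described by two parameters from $B$ and each implying a complete $\phi$-type. For $d>1$ the set of realisations of a $\phi$-type can be complicated (think of a polytope with $n$ facets), but it is still a union of \emph{cells}: instances over $B$ of one fixed formula, each of which implies the type. This is the uniform version of \emph{compressibility}, the notion from \cite{Sim20} which Bays, Kaplan and Simon \cite{BKS} developed into an isolation notion for NIP theories. Among NIP theories, it holds for all formulas exactly in the distal ones \cite{CS}.

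One can ask how many parameters are needed to describe a single type; see \cite{BKS}, and \cite{Cai} for the related sample compression problem. For geometric applications, what matters is instead the number of cells needed to compress all the types together. The final remark of \cite{BKS} points out that its approach gives no bound on this exponent.

For the real field this is the decomposition problem of computational geometry: can an arrangement of $n$ algebraic surfaces in $\R^d$ be cut into roughly $n^d$ pieces of constant complexity? The vertical decomposition of Chazelle, Edelsbrunner, Guibas and Sharir \cite{CEGS} has roughly $n^{2d-3}$ pieces for $d\geq3$, and Koltun \cite{Kol} improved the bound to $O(n^{2d-4+\eps})$ for $d\geq4$. This leaves a gap for every $d\geq5$. Polynomial partitioning \cite{Guth} avoids the problem in some applications, such as point location \cite{AAEZ}, but it uses polynomials whose degree depends on $\eps$ and it is specific to the algebraic setting. For o-minimal expansions of fields, Chernikov, Galvin and Starchenko \cite{CGS} obtained $O(n^2)$ cells in the plane. In higher dimension the known exponent is $2d-2$, and for weakly o-minimal theories it is $2d-1$; see \cite{And}.

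In this paper we obtain the exponent $d$ in every dimension and every weakly o-minimal theory (Theorem~\ref{thm:main}). More precisely, the space can be covered by
\[ n^d\exp\bigl(O((\log\log n)^d)\bigr) \]
cells, and partitioned into $O_\eps(n^{d+\eps})$ cells for every $\eps>0$. The formula defining the cells does not depend on $\eps$, and its parameters come from $B$.

The factor $2$ in the earlier exponents has a simple source. To describe a cell over a base of dimension $d-1$ one names a floor and a ceiling, and each costs a factor of $n$. We pay only for the floor. Once it is fixed, the base is divided into $O(n)$ regions according to which ceiling comes first. These regions are complicated, but any \emph{two} of them are separated by one simple formula, which compares the two ceilings. Our separation theorem (Theorem~\ref{thm:separation}) says that separating $n$ such regions from one another costs hardly more than decomposing an arrangement of $n$ sets, although there are about $n^2$ comparisons. It holds in any NIP theory in which the base has small covers.

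We give three applications:

$\bullet$ Arrangements of $n$ semialgebraic sets of bounded complexity in $\R^d$ have decompositions into $O_\eps(n^{d+\eps})$ cells of bounded complexity, and definable families have $(1/r)$-cuttings of size $O_\eps(r^{d+\eps})$ (Corollaries~\ref{cor:real} and~\ref{cor:cutting}).

$\bullet$ The domain of the lower envelope of $n$ functions of $d$ variables from a definable family splits into $O_\eps(n^{d+\eps})$ cells, on each of which a single function is lowest (Corollary~\ref{cor:envelope}).

$\bullet$ The bound of Fox, Pach, Sheffer, Suk and Zahl \cite{FPSSZ} for Zarankiewicz's problem in semialgebraic graphs holds for graphs definable in any weakly o-minimal theory, in all dimensions (Corollary~\ref{cor:Zarankiewicz}).

Several ingredients are classical. Passing from decompositions to cuttings by sampling goes back to \cite{Cla,HW}, and iterating cuttings to \cite{Cha}. Choosing sets which are rarely crossed is the idea of \cite{CW}, and combining duality, nets and a fractional Helly theorem is the method of \cite{AK,Mat}. To our knowledge, what is new is Lemma~\ref{lem:pairs} and its use for separated regions, together with the last step of Theorem~\ref{thm:separation}, which brings the complexity of the cells back down to a constant. We construct a different decomposition from the vertical one, and prove nothing about the size of the latter.

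\section{Preliminaries}

\subsection{Languages, formulas and types}
Throughout, $T$ is a complete NIP theory and $\U\vDash T$ is a monster model; see \cite{Sim15} for background. Tuples of variables are finite, and $\U^x$ is the set of tuples of the sort of $x$. Parameters which stay fixed are added to the language. For a formula $\phi(x;y)$ and $b\in\U^y$, we write $\phi(\U;b)\subseteq\U^x$ for the set it defines.

Implicit constants depend only on the formulas involved, and on $\eps$ when we write $O_\eps$. They never depend on parameter sets. A \defn{measure} is always a finitely supported probability measure. For real $r\geq1$ we put
\[ \ell(r):=\log\log(r+16)\geq1 . \]

\subsection{VC-dimension and NIP}
By NIP, a set system given by a definable relation has finite VC-dimension, and the same bound holds for its restrictions. This remains true if the ground set is divided into finitely many parts, with a definable relation on each. We use three standard facts. In the first two, $\G$ is a family of subsets of a finite set $\C$, of VC-dimension at most $v$.

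\begin{fact}[Sauer--Shelah]\label{fac:Sauer}
For any $c_1,\dots,c_m\in\C$, there are at most $(m+1)^v$ sets of the form $\set{i}{c_i\in G}$ with $G\in\G$.
\end{fact}

\begin{fact}[\cite{HW}]\label{fac:net}
For any measure $\lambda$ on $\C$ and any $r\geq1$, there is a non-empty subset of $\C$ of size at most $C_v\,r\log(2r)$ which meets every $G\in\G$ with $\lambda(G)\geq1/r$. Here $C_v$ depends only on $v$.
\end{fact}

\begin{fact}[Minimax]\label{fac:minimax}
Let $A,A'$ be non-empty finite sets, $R\subseteq A\times A'$ and $\delta\in\R$. Suppose that for every measure $\nu$ on $A'$ there is $a\in A$ with $\nu(\set{a'}{(a,a')\in R})\leq\delta$. Then there is a measure $\lambda$ on $A$ with $\lambda(\set{a}{(a,a')\in R})\leq\delta$ for every $a'\in A'$. The same holds with $\geq$ in both places.
\end{fact}

\subsection{Compressible types and cells}

\begin{definition}
Let $\Phi$ be a finite set of formulas $\phi(x;y)$, and let $B\subseteq\U^y$ be finite and non-empty.
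\begin{itemize}
\item A parameter $b\in\U^y$ \defn{$\Phi$-crosses} a set $X\subseteq\U^x$ if, for some $\phi\in\Phi$, the set $X$ meets both $\phi(\U;b)$ and its complement.
\item A \defn{scheme} is a finite set $\Theta$ of formulas $\theta(x;y_1,\dots,y_k)$, with each $y_i$ of the sort of $y$. A \defn{$\Theta$-cell over $B$} is a non-empty set $\theta(\U;b_1,\dots,b_k)$ with $\theta\in\Theta$ and $b_1,\dots,b_k\in B$.
\item A \defn{$(\Phi,B)$-cover} is a finite family of sets with union $\U^x$, none of which is $\Phi$-crossed by an element of $B$. It is a \defn{$(\Phi,B)$-decomposition} if the sets are pairwise disjoint.
\end{itemize}
\end{definition}

\begin{remark}
Given a $(\Phi,B)$-cover by $\Theta$-cells over $B$, the formula defining a cell which contains $a$ belongs to $\tp(a/B)$ and implies $\tp_\Phi(a/B)$. So it compresses this $\Phi$-type in the sense of \cite{BKS}. When $|B|\geq2$, a scheme can be coded by a single formula in the usual way.

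We will apply the definition to formulas whose parameter variable is a tuple of $j$ copies of $y$. A cell over a subset of $B^j$ is then a cell over $B$, for the same formulas with their variables regrouped. We do this regrouping, and add dummy variables, without comment.
\end{remark}

\begin{definition}
Let $\rho,e\geq1$. The tuple $x$ has \defn{covers of order $(\rho,e)$} if for every $\Phi$ there is a scheme $\Theta$ such that every non-empty $B$ with $|B|\leq n$ has a $(\Phi,B)$-cover by at most $n^\rho\exp(O(\ell(n)^e))$ $\Theta$-cells over $B$.

It has \defn{polynomial decompositions} if for every $\Phi$ there are $\Theta$ and $c$ such that every non-empty finite $B$ has a $(\Phi,B)$-decomposition into $O(|B|^c)$ $\Theta$-cells over $B$.
\end{definition}

\begin{lemma}\label{lem:cutting}
Let $\Phi,\Theta$ be given, and let $F$ be a non-decreasing function such that every non-empty finite $B$ has a $(\Phi,B)$-cover by at most $F(|B|)$ $\Theta$-cells over $B$. Then for every measure $\nu$ on a finite set $B$ and every $r\geq1$, $\U^x$ is covered by at most $F(O(r\log2r))$ $\Theta$-cells over $B$, each of which is $\Phi$-crossed by a set of parameters of $\nu$-measure less than $1/r$. If the given covers are decompositions, these cells can be taken disjoint.

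In particular, if $x$ has covers of order $(\rho,e)$, then for a suitable $\Theta$ the number of cells is at most $r^\rho\exp(O(\ell(r)^e))$.
\end{lemma}
\begin{proof}
The sets $\set{b\in B}{b\text{ $\Phi$-crosses }\Delta}$, for $\Delta$ a $\Theta$-cell, form a family of bounded VC-dimension. Apply Fact~\ref{fac:net} to this family to get $B_0\subseteq B$, and take a $(\Phi,B_0)$-cover. For the last statement, note that $\log(2r)=\exp(O(\ell(r)))$ and $\ell(O(r\log 2r))=O(\ell(r))$.
\end{proof}

\begin{lemma}\label{lem:cover}
Let $\C$ be a finite family of $\Theta$-cells and $K\geq1$. Suppose that for every measure $\mu$ on $\U^x$ there is $\Delta\in\C$ with $\mu(\Delta)\geq1/K$. Then $O(K\log2K)$ members of $\C$ cover $\U^x$.
\end{lemma}
\begin{proof}
Choose one point from each atom of the Boolean algebra generated by $\C$. Applying Fact~\ref{fac:minimax} to these points, we get a measure on $\C$ for which each set $\set{\Delta\in\C}{a\in\Delta}$, $a\in\U^x$, has measure at least $1/K$. These sets form a family of bounded VC-dimension, so Fact~\ref{fac:net} applies.
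\end{proof}

\section{Separation}

Here we show that pairwise separated regions can be separated all at once by few cells. Section~\ref{sec:set systems} contains the combinatorial core. In Section~\ref{sec:round} we use it to reduce the number of regions meeting each cell, and in Section~\ref{sec:iteration} we iterate this reduction.

\subsection{Set systems of finite VC-dimension}\label{sec:set systems}

The first lemma is a special case of Matou\v{s}ek's fractional Helly theorem \cite{Mat}. We include his argument.

\begin{lemma}\label{lem:Helly}
For every $v$ there is $\beta\in(0,1)$ such that the following holds. Let $\lambda$ be a measure on a finite set $\C$, and let $\G$ be a family of subsets of $\C$ of VC-dimension at most $v$, with $\lambda(G)\leq\beta$ for all $G\in\G$. Then $v+1$ independent $\lambda$-random points lie in a common member of $\G$ with probability at most $1/2$.
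\end{lemma}
\begin{proof}
Choose $m$ with $\binom m{v+1}\geq4(m+1)^v$, and let $\beta=1/(2m)$. Let $p$ be the probability in question, and pick $c_1,\dots,c_m$ independently according to $\lambda$.

Fix a set $S$ of $v+1$ indices. With probability $p$, some $G\in\G$ contains all the $c_i$ with $i\in S$. Choose such a $G$ depending only on these points. The other points all avoid it with probability at least $(1-\beta)^m\geq1/2$, and then $S=\set{i}{c_i\in G}$. Summing over $S$ and using Fact~\ref{fac:Sauer}, we get $\frac p2\binom m{v+1}\leq(m+1)^v$. So $p\leq1/2$.
\end{proof}

In the next lemma nothing is assumed about the VC-dimension of the sets $H_i$.

\begin{lemma}\label{lem:pairs}
Let $v,\beta$ be as in Lemma~\ref{lem:Helly} and let $\delta>0$. Let $\lambda$ be a measure on a finite set $\C$, and let $\G$ be a family of subsets of $\C$ of VC-dimension at most $v$, with $\lambda(G)\leq\delta$ for all $G\in\G$. Let $(H_i)_{i\in I}$ be a finite family of subsets of $\C$ such that for all $i\neq i'$, the intersection $H_i\cap H_{i'}$ is contained in some member of $\G$. Then
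\[ \sum_{i\in I}\lambda(H_i)\ \leq\ |I|\,\frac\delta\beta+2\Bigl(\frac\beta\delta\Bigr)^{v}. \]
\end{lemma}
\begin{proof}
Let $J=\set{i\in I}{\lambda(H_i)\geq\delta/\beta}$. The indices outside $J$ contribute at most $|I|\delta/\beta$ to the sum.

For $i\in J$, let $E_i\subseteq H_i^{v+1}$ be the set of tuples whose entries do not lie in a common member of $\G$. The measure $\lambda$ conditioned on $H_i$ gives each $G\in\G$ measure at most $\beta$. So by Lemma~\ref{lem:Helly}, $E_i$ has product measure at least $\lambda(H_i)^{v+1}/2$. The sets $E_i$ are pairwise disjoint, since the entries of a tuple in $H_i^{v+1}\cap H_{i'}^{v+1}$ do lie in a common member of $\G$. Hence $\sum_{i\in J}\lambda(H_i)^{v+1}\leq2$, and
\[ \sum_{i\in J}\lambda(H_i)\leq\Bigl(\frac\beta\delta\Bigr)^v\sum_{i\in J}\lambda(H_i)^{v+1}\leq2\Bigl(\frac\beta\delta\Bigr)^v. \qedhere\]
\end{proof}

\subsection{One round of separation}\label{sec:round}

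For the rest of this section, we assume that $x$ has covers of order $(\rho,e)$. We fix a finite set $\Phi$ of formulas $\phi(x;y)$ and a finite set $\Psi$ of formulas $\psi(x;y,y')$.

\begin{definition}
A family $(R_i)_{i\in I}$ of subsets of $\U^x$ is \defn{$\Psi$-separated over $B$} if for all distinct $i,i'\in I$ there are $\psi\in\Psi$ and $b,b'\in B$ such that $\psi(x;b,b')$ holds throughout one of $R_i,R_{i'}$ and fails throughout the other. We call $(b,b')$ a \defn{separating pair} for $i,i'$.
\end{definition}

The regions $R_i$ need not be definable. The point of the definition is that a set which meets both $R_i$ and $R_{i'}$ is $\Psi$-crossed by their separating pair.

\begin{lemma}\label{lem:round}
There are a scheme $\Theta_0$ and an integer $q\geq2$ with the following property. Let $B$ be finite and non-empty, and let $(R_i)_{i\in I}$ be $\Psi$-separated over $B$. Let $B'\subseteq B$ and $I'\subseteq I$, and let $m,r\geq1$ be reals with
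\[ |B'|\leq m,\qquad |I'|\leq m,\qquad 2(2r)^{q-1}\leq m. \]
Then $\U^x$ is covered by at most $r^\rho\exp(O(\ell(r)^e))$ $\Theta_0$-cells over $B$, each of which is $\Phi$-crossed by at most $m/r$ elements of $B'$ and meets $R_i$ for at most $m/r$ indices $i\in I'$.
\end{lemma}
\begin{proof}
Let $\Xi=\Phi\cup\Psi$, viewed as a set of formulas in $(x;y,y')$, and let $\Theta_0$ be the scheme given for $\Xi$ by the last part of Lemma~\ref{lem:cutting}. For a pair $w$ of parameters, let $G_w$ be the set of $\Theta_0$-cells which are $\Xi$-crossed by $w$. Let $v$ bound the VC-dimension of the family of all $G_w$, let $\beta$ be as in Lemma~\ref{lem:Helly}, and put $q=v+2$.

Given $B,B',I',m,r$, put $\delta=\beta/(2r)$. By Lemma~\ref{lem:cutting}, there is
\[ K=r^\rho\exp(O(\ell(r)^e)) \]
such that for every measure on $B^2$, the space $\U^x$ is covered by at most $K$ $\Theta_0$-cells over $B$, each $\Xi$-crossed by a set of pairs of measure at most $\delta/2$. Call a $\Theta_0$-cell over $B$ \emph{good} if it satisfies the two conditions in the conclusion of the lemma.

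\begin{claim*}
For every measure $\mu$ on $\U^x$, there is a good cell $\Delta$ with $\mu(\Delta)\geq1/K$.
\end{claim*}
\begin{proof}
Let $\C$ be the finite set of $\Theta_0$-cells $\Delta$ over $B$ such that $\mu(\Delta)\geq1/K$ and $\Delta$ is $\Phi$-crossed by at most $m/r$ elements of $B'$.

Let $\nu$ be any measure on $B^2$. Let $\nu_0$ be the uniform measure on $\set{(b,b)}{b\in B'}$, or $\nu_0=\nu$ if $B'$ is empty. Take a cover by at most $K$ cells as above for the measure $(\nu+\nu_0)/2$. One of its cells, say $\Delta$, has $\mu(\Delta)\geq1/K$. The set of pairs which $\Xi$-cross $\Delta$ has measure at most $\delta$ for both $\nu$ and $\nu_0$. As $\delta|B'|\leq m/r$, we have $\Delta\in\C$.

Since $\nu$ was arbitrary, Fact~\ref{fac:minimax} gives a measure $\lambda$ on $\C$ such that
\[ \lambda(G_w\cap\C)\leq\delta\quad\text{for \emph{every} }w\in B^2. \]
For $i\in I'$, let $H_i=\set{\Delta\in\C}{\Delta\cap R_i\neq\emptyset}$. If $w$ is a separating pair for $i,i'$, then $H_i\cap H_{i'}\subseteq G_w$. So by Lemma~\ref{lem:pairs},
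\[ \sum_{i\in I'}\lambda(H_i)\leq\frac m{2r}+2(2r)^v\leq\frac mr, \]
where the last step uses $2(2r)^{v+1}\leq m$. The sum on the left is the expected number of indices $i\in I'$ for which a $\lambda$-random cell meets $R_i$. Hence some cell in $\C$ is good.
\end{proof}

By Lemma~\ref{lem:cover}, $O(K\log2K)$ good cells cover $\U^x$. Since $\log2K=\exp(O(\ell(r)))$, this is the required bound.
\end{proof}

\subsection{The separation theorem}\label{sec:iteration}

Iterating Lemma~\ref{lem:round} produces sets of growing complexity. However, each of them is built from very few cells, so we can afford to decompose it again at the end. This is what makes the final scheme independent of the number of rounds.

\begin{theorem}\label{thm:separation}
Suppose that $x$ has covers of order $(\rho,e)$, and let $\Phi,\Psi$ be as above. In the following, $B$ is finite and non-empty, $(R_i)_{i\in I}$ is $\Psi$-separated over $B$, and $|B|,|I|\leq n$.
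\begin{enumerate}[(i)]
\item There is a scheme $\Theta$ such that for all such data, there is a $(\Phi,B)$-cover by at most $n^\rho\exp(O(\ell(n)^{e+1}))$ $\Theta$-cells over $B$, each meeting at most one $R_i$.
\item If $x$ also has polynomial decompositions, there is a scheme $\Theta$ such that for every $\eps>0$ and all such data, there is a $(\Phi,B)$-decomposition into $O_\eps(n^{\rho+\eps})$ $\Theta$-cells over $B$, each meeting at most one $R_i$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $\Theta_0$ and $q$ be as in Lemma~\ref{lem:round}. We describe the construction for both parts together, and then choose the numbers.

\emph{The tree.} Suppose we are given reals $r_0,\dots,r_{h-1}\geq1$ such that the numbers $m_0=n$, $m_{j+1}=m_j/r_j$ satisfy
\begin{equation}\label{eqn:condition}
2(2r_j)^{q-1}\leq m_j\qquad(j<h).
\end{equation}
We build a tree of height $h$. Each node $\sigma$ at level $j$ carries a definable set $X_\sigma\subseteq\U^x$ and sets $B_\sigma\subseteq B$ and $I_\sigma\subseteq I$, such that:
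\begin{itemize}
\item $|B_\sigma|,|I_\sigma|\leq m_j$;
\item no $b\in B\setminus B_\sigma$ $\Phi$-crosses $X_\sigma$;
\item $X_\sigma\cap R_i=\emptyset$ for all $i\in I\setminus I_\sigma$.
\end{itemize}
At the root we take $\U^x$, $B$ and $I$. Given $\sigma$ at level $j<h$, apply Lemma~\ref{lem:round} to $B_\sigma,I_\sigma,m_j,r_j$ to get cells $\Delta_1,\Delta_2,\dots$ covering $\U^x$. The node $\sigma$ has one child $\tau$ for each $\Delta_k$. We let $B_\tau$ consist of those $b\in B_\sigma$ which $\Phi$-cross $\Delta_k$, and $I_\tau$ of those $i\in I_\sigma$ for which $R_i$ meets $\Delta_k$. Finally, we let
\[ X_\tau=X_\sigma\cap\Delta_k\ \text{ for (i)},\qquad X_\tau=(X_\sigma\cap\Delta_k)\setminus\bigcup_{k'<k}\Delta_{k'}\ \text{ for (ii)}. \]
The three conditions are preserved. The sets at the leaves cover $\U^x$, and in (ii) they are disjoint.

\emph{Refining the leaves.} View $\Xi'=\Theta_0\cup\Phi\cup\Psi$ as a set of formulas with a common parameter variable, which is a tuple of copies of $y$. Let $\Theta$ be the scheme given for $\Xi'$ by the existence of covers of order $(\rho,e)$ in (i), and by the existence of polynomial decompositions in (ii). It depends only on $\Phi$ and $\Psi$.

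For a leaf $\sigma$, let $W_\sigma$ be a smallest non-empty set of tuples from $B$ which contains the parameters of all the $\Theta_0$-cells used to define $X_\sigma$, the elements of $B_\sigma$, and a separating pair for any two indices in $I_\sigma$. Take a $(\Xi',W_\sigma)$-cover, or decomposition, by $\Theta$-cells over $W_\sigma$, and keep the cells which meet $X_\sigma$.

Let $\Delta$ be a cell that we keep. As $X_\sigma$ is a Boolean combination of sets which are constant on $\Delta$, we have $\Delta\subseteq X_\sigma$. So $\Delta$ is not $\Phi$-crossed by any $b\notin B_\sigma$ and meets no $R_i$ with $i\notin I_\sigma$. By the choice of $W_\sigma$, it is not $\Phi$-crossed by any $b\in B_\sigma$, and it meets at most one $R_i$ with $i\in I_\sigma$. Thus the cells kept at all the leaves form a cover, or decomposition, as required. It remains to count them.

\emph{Counting for (i).} Let $m_*=2^{q^2}$. As long as $m_j\geq m_*$, put $r_j=m_j^{1/q}$, and let $h$ be least with $m_h<m_*$. For $j<h$ we have $r_j\geq2^q$, which gives \eqref{eqn:condition}. Since $\log m_j=(1-1/q)^j\log n$, we have $h=O(\ell(n))$. Also $\prod_{j<h}r_j=n/m_h\leq n$. So the number of leaves is at most
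\[ \prod_{j<h}r_j^\rho\exp(O(\ell(r_j)^e))\leq n^\rho\exp(O(\ell(n)^{e+1})). \]
Each leaf is an intersection of $h$ cells, so $|W_\sigma|\leq h+m_*+m_*^2+1=O(\ell(n))$. It therefore contributes at most $\exp(O(\ell(n)))$ cells, which is absorbed in the bound.

\emph{Counting for (ii).} Given $\eps$, fix $r\geq2$ so large that the bound $K$ on the number of cells in Lemma~\ref{lem:round} satisfies $K\leq r^{\rho+\eps/2}$. Let $m_*=2(2r)^{q-1}$, take all $r_j=r$, and let $h$ be least with $m_h<m_*$. Then \eqref{eqn:condition} holds and $r^h\leq n$. So there are at most $K^h\leq n^{\rho+\eps/2}$ leaves. Each is a Boolean combination of at most $Kh$ cells, so $|W_\sigma|\leq Kh+m_*+m_*^2+1=O_\eps(\log2n)$. The number of cells it contributes is polynomial in $|W_\sigma|$, and hence $O_\eps(n^{\eps/2})$.
\end{proof}

\section{Cell decompositions in weakly o-minimal theories}

In this section we prove the main theorem by induction on the number of variables. From now on \textbf{we assume that $T$ is weakly o-minimal}: $\U$ is linearly ordered, and every definable subset of $\U$ is a finite union of convex sets. Such a theory is NIP (see \cite{ADHMS}), and the theory of any o-minimal structure is weakly o-minimal.

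\subsection{Floors and ceilings}\label{sec:floors}

Let $t$ be a single variable, $x$ a possibly empty tuple, and $\Phi$ a finite set of formulas $\phi(x,t;y)$. By compactness, there is a bound $g$ on the number of convex components of the sets $\phi(a,\U;b)$. For $\phi\in\Phi$ and $1\leq i\leq g$, consider the set of $t$ lying strictly below the whole $i$-th component, and the set of $t$ which are less than or equal to some element of it. Take both to be empty if there is no $i$-th component. These are initial segments of $\U$, defined uniformly in $a,b$, and their difference is the $i$-th component.

Let $\Gamma$ be the finite set of formulas $\gamma(x,t;y)$ defining these initial segments, together with $t\neq t$ and $t=t$. Given a non-empty finite $B\subseteq\U^y$, put $\D=\Gamma\times B$. For $\alpha=(\gamma,b)\in\D$ and $a\in\U^x$, write
\[ D_\alpha(a)=\gamma(a,\U;b),\qquad D_\alpha=\set{(a,t)}{t\in D_\alpha(a)}. \]
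For each $a$, the sets $D_\alpha(a)$ form a chain which includes $\emptyset$ and $\U$. Each instance of $\Phi$ over $B$ is a Boolean combination of the $D_\alpha$. So a set which is contained in or disjoint from each $D_\alpha$ is not $\Phi$-crossed by any element of $B$.

Let $\Phi^\downarrow$ be the set of formulas
\[ \forall t\,\bigl(\gamma'(x,t;y')\rightarrow\gamma(x,t;y)\bigr)\qquad(\gamma,\gamma'\in\Gamma), \]
with parameter variable $(y,y')$. Their instances express $D_{\alpha'}(x)\subseteq D_\alpha(x)$. For $\Delta\subseteq\U^x$ and $\alpha,\alpha'\in\D$, the \defn{prism} over $\Delta$ with \defn{floor} $\alpha$ and \defn{ceiling} $\alpha'$ is
\[ \Delta[\alpha,\alpha']=\set{(a,t)}{a\in\Delta,\ t\in D_{\alpha'}(a)\setminus D_\alpha(a)}. \]
The non-empty prisms over $\Theta$-cells over $B$ are cells over $B$, for a scheme depending only on $\Theta$ and $\Phi$.

The following is the usual cylindrical decomposition.

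\begin{lemma}\label{lem:cylindrical}
Every tuple of variables has polynomial decompositions. A single variable has covers of order $(1,1)$.
\end{lemma}
\begin{proof}
For the empty tuple there is nothing to prove. Suppose $x$ has polynomial decompositions, and let $\Phi(x,t;y)$ and $B$ be given. Take a $(\Phi^\downarrow,B^2)$-decomposition of $\U^x$ of polynomial size. On each of its cells $\Delta$, the inclusions between the sets $D_\alpha(a)$ do not depend on $a\in\Delta$. So the prisms between consecutive members of the chain partition $\Delta\times\U$ into at most $|\D|$ sets, each contained in or disjoint from every $D_\alpha$. This gives a $(\Phi,B)$-decomposition of polynomial size. When $x$ is empty, its size is at most $|\D|=O(|B|)$.
\end{proof}

\subsection{Adding a variable}

\begin{proposition}\label{prop:step}
If $x$ has covers of order $(\rho,e)$, then $(x,t)$ has covers of order $(\rho+1,e+1)$.
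\end{proposition}
\begin{proof}
Let $\Phi(x,t;y)$ and $B$ be given, with $|B|\leq n$. We use the notation of Section~\ref{sec:floors}, and fix an arbitrary linear order $\prec$ on $\D$ to break ties.

Fix a floor $\alpha=(\gamma_0,b_0)\in\D$. If $a\in\U^x$ and $D_\alpha(a)\neq\U$, then among the indices $\kappa\in\D$ with $D_\kappa(a)\supsetneq D_\alpha(a)$, consider those for which $D_\kappa(a)$ is smallest. Call the $\prec$-least of them the \emph{ceiling of $a$}. Let $R_\kappa$ be the set of $a$ whose ceiling is $\kappa$.

For $\kappa\prec\kappa'$, the formula
\[ D_\alpha(x)\subsetneq D_\kappa(x)\ \wedge\ \bigl(D_{\kappa'}(x)\subseteq D_\alpha(x)\ \vee\ D_\kappa(x)\subseteq D_{\kappa'}(x)\bigr) \]
holds throughout $R_\kappa$. It fails throughout $R_{\kappa'}$, because at a point satisfying it, either $\kappa'$ is not above the floor or $\kappa$ is preferred to $\kappa'$. So $(R_\kappa)_{\kappa\in\D}$ is $\Psi$-separated over $\{b_0\}\times B$, for a finite set $\Psi$ depending only on $\Phi$.

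Apply Theorem~\ref{thm:separation}(i) to $\Phi^\downarrow$, $\Psi$ and the parameter set $\{b_0\}\times B$. Both this set and $\D$ have size at most $|\Gamma|n$. We get a cover $\C_\alpha$ of $\U^x$ by at most $n^\rho\exp(O(\ell(n)^{e+1}))$ cells over $B$, for a scheme depending only on $\Phi$, such that for each $\Delta\in\C_\alpha$:
\begin{enumerate}[(a)]
\item for each $\kappa\in\D$, the truth value of $D_\kappa(a)\subseteq D_\alpha(a)$ is constant for $a\in\Delta$;
\item $\Delta$ meets at most one $R_\kappa$.
\end{enumerate}

Suppose that $\Delta\in\C_\alpha$ meets $R_\kappa$. By (a), applied to an index for the formula $t=t$, we have $D_\alpha(a)\neq\U$ for all $a\in\Delta$. So every point of $\Delta$ has a ceiling, and $\Delta\subseteq R_\kappa$ by (b). Put $\Delta^*=\Delta[\alpha,\kappa]$.

We check that $\Delta^*$ is contained in or disjoint from each $D_{\kappa'}$. By (a), there are two cases. If $D_{\kappa'}(a)\subseteq D_\alpha(a)$ for all $a\in\Delta$, then $\Delta^*$ is disjoint from $D_{\kappa'}$. Otherwise $D_{\kappa'}(a)\supsetneq D_\alpha(a)$ for all $a\in\Delta$. Then $D_\kappa(a)\subseteq D_{\kappa'}(a)$ by the definition of the ceiling, so $\Delta^*\subseteq D_{\kappa'}$. Hence no element of $B$ $\Phi$-crosses $\Delta^*$.

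Now let $\alpha$ vary. The prisms $\Delta^*$ cover $\U^x\times\U$. Indeed, given $(a,t)$, choose $\alpha$ such that $D_\alpha(a)$ is the largest member of the chain which does not contain $t$. Relative to this floor, $a$ has a ceiling $\kappa$, and $t\in D_\kappa(a)\setminus D_\alpha(a)$. Any $\Delta\in\C_\alpha$ containing $a$ meets $R_\kappa$, and $(a,t)\in\Delta^*$.

There are at most $|\Gamma|n$ floors, so the number of prisms is at most
\[ n^{\rho+1}\exp(O(\ell(n)^{e+1})). \qedhere\]
\end{proof}

\begin{theorem}\label{thm:main}
Let $T$ be weakly o-minimal, and let $\Phi$ be a finite set of formulas $\phi(x;y)$ with $|x|=d\geq1$. There is a scheme $\Theta$ such that for every $B\subseteq\U^y$ of finite size $n\geq1$:
\begin{enumerate}[(i)]
\item there is a $(\Phi,B)$-cover by at most $n^d\exp(O(\ell(n)^d))$ $\Theta$-cells over $B$;
\item for every $\eps>0$, there is a $(\Phi,B)$-decomposition into $O_\eps(n^{d+\eps})$ $\Theta$-cells over $B$.
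\end{enumerate}
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:cylindrical}, Proposition~\ref{prop:step} and induction, $x$ has covers of order $(d,d)$. This is (i). As $x$ also has polynomial decompositions, (ii) follows from Theorem~\ref{thm:separation}(ii) with $I=\emptyset$. Take the union of the two schemes.
\end{proof}

\begin{remark}
The exponent cannot be improved: the formulas $x_i<y$ for $1\leq i\leq d$ have at least $n^d$ types over any $n$ elements of $\U$. Since the cells are defined over $B$, the theorem holds in every model of $T$ containing $B$.
\end{remark}

\begin{remark}
The distal cell decompositions of \cite{CGS} are also required to be canonical, in the sense that a first-order rule selects the cells from $B$. Ours depend on choices, and we do not claim this. The cutting lemma, which is the main use of that notion, does not need it: see Corollary~\ref{cor:cutting}.
\end{remark}

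\begin{question}
Can the bound in Theorem~\ref{thm:main} be improved to $O(n^d)$, or to $n^d(\log n)^{O(1)}$?
\end{question}

\begin{question}
Suppose $T$ is distal and $x=x$ has finite dp-rank $k$. Are there always $(\Phi,B)$-covers by $|B|^{k+o(1)}$ cells? The order on $\U$ played no role in Theorem~\ref{thm:separation}, but it is essential in Proposition~\ref{prop:step}.
\end{question}

\section{Applications}

We continue to assume that $T$ is weakly o-minimal.

\subsection{Arrangements and cuttings}

\begin{corollary}\label{cor:real}
Let $\mathcal F$ be a definable family of subsets of $\R^d$ in an o-minimal expansion of the real field. There is a definable family $\mathcal F'$ of sets, each homeomorphic to an open cube of some dimension $\leq d$, with the following property. For any $S_1,\dots,S_n\in\mathcal F$ and any $\eps>0$, there is a partition of $\R^d$ into $O_\eps(n^{d+\eps})$ members of $\mathcal F'$, each contained in or disjoint from every $S_i$.

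In particular, an arrangement of $n$ semialgebraic sets of bounded description complexity in $\R^d$ has such a decomposition into semialgebraic cells whose description complexity is bounded independently of $n$ and $\eps$.
\end{corollary}
\begin{proof}
Take $\Theta$ from Theorem~\ref{thm:main}. For each $\theta(x;z)\in\Theta$, apply o-minimal cell decomposition to the set defined by $\theta$, with the variables $z$ ordered first \cite[Chapter~3]{vdD}. Taking fibres, we partition every $\Theta$-cell into a bounded number of o-minimal cells, all from a single definable family. For the last statement, the semialgebraic sets of a given description complexity form a definable family in the real field, and by quantifier elimination the members of any definable family have bounded description complexity.
\end{proof}

\begin{corollary}\label{cor:cutting}
Let $\Phi$ be a finite set of formulas $\phi(x;y)$ with $|x|=d$. There is a scheme $\Theta$ such that for every $\eps>0$, every non-empty finite $B$ and every $r\geq1$, there is a partition of $\U^x$ into $O_\eps(r^{d+\eps})$ $\Theta$-cells over $B$, each $\Phi$-crossed by at most $|B|/r$ elements of $B$.
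\end{corollary}
\begin{proof}
Apply Lemma~\ref{lem:cutting} to Theorem~\ref{thm:main}(ii), with $\nu$ uniform on $B$.
\end{proof}

\subsection{Lower envelopes}

Sharir \cite{Sha} proved that the lower envelope of $n$ algebraic functions of $d$ variables and bounded degree has $O_\eps(n^{d+\eps})$ faces. The faces themselves can be complicated. The separation theorem gives a subdivision of the same size into simple pieces.

\begin{corollary}\label{cor:envelope}
Let $f(x;y)$ be a definable function with values in $\U$, where $|x|=d$. There is a scheme $\Theta$ such that for every $B\subseteq\U^y$ of finite size $n\geq1$ and every $\eps>0$, there is a partition of $\U^x$ into $O_\eps(n^{d+\eps})$ $\Theta$-cells over $B$ with the following property: for each cell $\Delta$ there is $b\in B$ such that
\[ f(a;b)=\min_{b'\in B}f(a;b')\quad\text{for all }a\in\Delta. \]
If the cells may overlap, then $n^d\exp(O(\ell(n)^{d+1}))$ of them suffice.
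\end{corollary}
\begin{proof}
Order $B$ arbitrarily, and let $R_b$ be the set of $a$ for which $b$ is the first parameter attaining the minimum. These regions partition $\U^x$. If $b$ precedes $b'$, then $f(x;b)\leq f(x;b')$ holds throughout $R_b$ and fails throughout $R_{b'}$. Since $x$ has covers of order $(d,d)$ and polynomial decompositions, Theorem~\ref{thm:separation} applies.
\end{proof}

In particular, the set of points of $\U^{d+1}$ lying below the envelope splits into $O_\eps(n^{d+\eps})$ prisms of bounded complexity. The exponent is one less than for the whole arrangement of the graphs.

\subsection{Zarankiewicz's problem}

The following was proved for semialgebraic relations in \cite{FPSSZ}. In o-minimal expansions of fields, the case $d_1=d_2=2$ is proved without the $\eps$ in \cite{CGS} (see also \cite{BR}), and the bounds in higher dimension involved the larger exponents discussed in the introduction \cite{And}. The deduction from the cutting lemma is standard, and follows \cite{CGS,FPSSZ}.

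\begin{corollary}\label{cor:Zarankiewicz}
Let $E\subseteq\U^{d_1}\times\U^{d_2}$ be definable, where $d_1,d_2\geq2$, and let $u\geq1$ and $\eps>0$. There is $C$ such that whenever $P\subseteq\U^{d_1}$ and $Q\subseteq\U^{d_2}$ have finite sizes $m$ and $n$, and $E\cap(P\times Q)$ contains no $K_{u,u}$, we have
\[ |E\cap(P\times Q)|\leq C\Bigl(m^{\frac{d_2(d_1-1)}{d_1d_2-1}+\eps}\,n^{\frac{d_1(d_2-1)}{d_1d_2-1}+\eps}+m+n\Bigr). \]
\end{corollary}
\begin{proof}
Fix $\eta>0$ and put $t_i=d_i+\eta$. In this proof, constants may depend on $E$, $u$ and $\eta$. Write $e(P,Q)=|E\cap(P\times Q)|$, and assume $m,n\geq1$. By Corollary~\ref{cor:cutting}, for every $r\geq1$ we can partition $\U^{d_1}$ into at most $C_0r^{t_1}$ cells, each crossed by at most $n/r$ elements of $Q$. Note that:
\begin{itemize}
\item[$(*)$] if a cell contains at least $u$ points of $P$, then each of these points has fewer than $u$ neighbours among the elements of $Q$ which do not cross the cell.
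\end{itemize}
Indeed, such a neighbour is adjacent to every point of the cell.

Suppose $m\geq uC_0$, and take $r=(m/uC_0)^{1/t_1}$. Then some cell contains at least $u$ points of $P$, so some point of $P$ has degree $O(1+nm^{-1/t_1})$. This is trivially true for smaller $m$ as well. Deleting points of $P$ one at a time, and then exchanging the roles of the two sides, we get
\begin{equation}\label{eqn:weak}
e(P,Q)=O(m+nm^{1-1/t_1}),\qquad e(P,Q)=O(n+mn^{1-1/t_2}).
\end{equation}

Now suppose $m^{t_2}\geq n$, and put
\[ r=\Bigl(\frac{m^{t_2}}n\Bigr)^{\frac1{t_1t_2-1}}\geq1,\qquad s=\frac nr=\Bigl(\frac{n^{t_1}}m\Bigr)^{\frac{t_2}{t_1t_2-1}}. \]
Then $m/r^{t_1}=s^{1/t_2}$. We claim that some point of $P$ has degree $O(1+s^{1-1/t_2})$.

If $s^{1/t_2}<uC_0$, then $n^{t_1}=O(m)$. The first bound in \eqref{eqn:weak} then gives $e(P,Q)=O(m)$, and the claim follows. Otherwise, some cell contains $m'\geq s^{1/t_2}/C_0\geq u$ points of $P$, and it is crossed by at most $s$ elements of $Q$. By $(*)$ and the second bound in \eqref{eqn:weak}, the degrees of these points sum to $O(m'+s+m's^{1-1/t_2})$. Dividing by $m'$ proves the claim.

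Delete such a point and repeat, until fewer than $n^{1/t_2}$ points are left. By \eqref{eqn:weak}, the points which are left are incident to $O(n)$ edges. As $(t_2-1)/(t_1t_2-1)<1$, the number of deleted edges is
\[ O\Bigl(\sum_{j=1}^m\bigl(1+n^{\frac{t_1(t_2-1)}{t_1t_2-1}}j^{-\frac{t_2-1}{t_1t_2-1}}\bigr)\Bigr)=O\Bigl(m+m^{\frac{t_2(t_1-1)}{t_1t_2-1}}\,n^{\frac{t_1(t_2-1)}{t_1t_2-1}}\Bigr). \]
We conclude by taking $\eta$ small enough.
\end{proof}

\end{document}
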